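\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\Nm}{\mathrm N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fB}{\mathfrak B}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\Re}{\operatorname{Re}}

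\begin{document}
\title{On the distance from products of dense sets to the squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $0<\delta\le1$ be fixed, let $N$ be large, and let
$A,B\subset\{1,\dots,N\}$ have at least $\delta N$ elements each. We prove
that there are $a\in A$, $b\in B$ and an integer $x$ such that
\[
 0<ab-x^2\le(\log N)^{\log2}\exp\bigl(C\sqrt{\log\log N}\bigr),
\]
where $C=C(\delta)$. The best previous bound for $|ab-x^2|$, due to Iwaniec
and S\'ark\"ozy (Journal of Number Theory, 1987), was $O((N\log N)^{1/2})$.
For every $\delta<1/4$ the new bound is optimal apart from the value of $C$,
even if $ab-x^2$ is allowed to be zero or negative. As an application, for
any dense set $B$ and almost all $a\le N$, the least nonzero fractional part
of $\sqrt{ab}$ with $b\in B$ is $(\log N)^{\log2+o(1)}/N$.
\end{abstract}

\tableofcontents

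\section{Introduction}

A recurring question in combinatorial number theory is how much arithmetic
structure is forced on sums and products by density alone.

In a \emph{hybrid problem}, one is given arbitrary dense sets $A,B$ of
integers and a special sequence, such as the primes or the squares, and asks
how closely $A+B$ or $AB$ must approach that sequence. The product set $AB$
need not contain a square, since congruence conditions may prevent it. The
natural quantity is therefore the following.

\begin{definition}
For $0<\delta\le1$, let
\[
 \Delta(N,\delta):=\max_{A,B}\ \min\{|ab-x^2|:a\in A,\ b\in B,\ x\in\Z\},
\]
where the maximum is over all $A,B\subset\{1,\dots,N\}$ with
$|A|,|B|\ge\delta N$.
\end{definition}

The trivial bound is $\Delta(N,\delta)\le N$. Iwaniec and S\'ark\"ozy saved a
square root.

\begin{theorem}[\cite{IS}]\label{thm:IS}
If $A,B\subset\{N+1,\dots,2N\}$ and $|A|,|B|\gg N$, then there are $a\in A$,
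$b\in B$ and an integer $x$ with $|ab-x^2|\ll(x\log x)^{1/2}$.
\end{theorem}

Zhai~\cite{Zhai} extended this to products of $k$ factors near a $k$th power,
and Zhao and Zhai~\cite{ZZ} treated the case in which $x$ is an almost-prime;
see \cite{ZZ} for further history. To our knowledge, the exponent $1/2$ in
Theorem~\ref{thm:IS} has not been improved. A counting heuristic suggests
that any positive exponent is admissible. As far as we know, this conjecture
goes back to Iwaniec and S\'ark\"ozy themselves.

In this paper we prove the conjecture and determine the true size of
$\Delta(N,\delta)$. The main theorem is the following.

\begin{theorem}\label{thm:main}
Let $0<\delta\le1$. There is $C=C(\delta)$ such that, for all sufficiently
large $N$ and all $A,B\subset\{1,\dots,N\}$ with $|A|,|B|\ge\delta N$, there
are $a\in A$, $b\in B$ and $x\in\Z$ with
\[
 0<ab-x^2\le(\log N)^{\log2}\exp\bigl(C\sqrt{\log\log N}\bigr).
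\]
\end{theorem}

One might expect $\Delta(N,\delta)$ to be bounded in terms of $\delta$. This
is false: Proposition~\ref{prop:sharp} gives a matching lower bound. For every
$0<\delta<1/4$ there are thus $c,C>0$ such that, for large $N$,
\[
 (\log N)^{\log2}e^{c\sqrt{\log\log N}}\le\Delta(N,\delta)
 \le(\log N)^{\log2}e^{C\sqrt{\log\log N}}.
\]
Some restriction on $\delta$ is needed here, since $\Delta(N,\delta)=0$ for
$\delta>1/2$. We make no claim of sharpness for $\Delta(N,\delta)$ when
$1/4\le\delta\le1/2$. Under the requirement $ab-x^2>0$, the exponent $\log2$
is sharp for every $\delta<1$, by Lemma~\ref{lem:residues}.

The exponent $\log 2$ also occurs in the work of Green and
Soundararajan~\cite{GS}, who showed that $(\log N)^{\log2}$ is the threshold
for the size of $d$ needed to write almost all $n\le N$ as $x^2+dy^2$. In our
problem, the integer represented is a product $ab$ from prescribed sets, and
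$y$ must be as small as a power of $\log\log N$.

\paragraph{Main ideas and novelties.}
We convert the problem into a count of near-coincidences. Suppose that $\fa$
and $\fb$ are ideals of $\Z[\sqrt{-d}]$, of norms $a$ and $b$, which lie in the
same class and make an angle $\theta$. Then $ab-x^2=ab\sin^2\theta$ for an
integer $x$. We therefore push $A$ and $B$ forward to a compact group that
records class and angle, and show that the two image measures overlap at a
scale slightly above $\sqrt d/N$. For this it suffices to show that their
smoothed $L^2$-energy comes almost entirely from the real characters.

The large sieve bounds the remaining energy by $O(N^2)$, which is the size of
the main term. The saving comes from product structure: conjugating a prime
factor of an ideal changes its angle and preserves its norm. This mechanism
underlies angular equidistribution on typical circles~\cite{EH}. Following
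Matom\"aki and Radziwi\l\l~\cite{MR}, we sort the characters according to the
first range of primes on which they oscillate.

For arbitrary sets, however, a range of primes saves only a constant factor,
so we cannot afford the losses in the mean value estimates of \cite{MR}. The
main new step removes these losses. It combines an amplified coincidence count
(Lemma~\ref{lem:amp}) with a transference inequality for the low spectrum of a
random walk (Lemma~\ref{lem:transfer}). The use of a pseudorandom majorant in
this step is in the spirit of Green~\cite{Green}.

It remains to find a field in which $A$ and $B$ both contain their share of
norms. An integer with $k$ prime factors is the norm of an ideal in a
proportion about $2^{-k}$ of quadratic fields, and typically
$k\approx\log\log N$. This explains the exponent. Our choice of discriminants,
the second moment argument over them, and the counting in the lower bound are
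adapted from \cite{GS}.

\paragraph{Structure of the paper.}
Section~2 establishes the energy estimate. Section~3 selects the field and
deduces Theorem~\ref{thm:main}. Section~4 applies it to fractional parts of
square roots, and Section~5 gives the extremal example.

Throughout, $\cL:=\log\log N$. We write $\omega(n)$ for the number of distinct
prime factors of $n$ and $\tau(n)$ for the number of its divisors. Classical
results quoted by name can be found in \cite{IK,Ten}.

\section{An energy estimate for ideals with prescribed norms}

Fix a large number $u$, and put $U:=\log u$ and
\[
 P_1:=\cL^{20},\qquad P_2:=\exp(\cL^2),\qquad P_*:=\exp(\cL^3),\qquad
 P_3:=N^{1/u^2}.
\]
For $j\in\{1,2,*,3\}$, let $\cP_j$ be the set of primes in $(P_j,P_j^u]$, and
let $\omega_j(n)$ count the primes of $\cP_j$ dividing $n$. For large $N$ these
four sets are disjoint, and $\sum_{p\in\cP_j}1/p=U+o(1)$. Let $\chi_d$ be the
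Kronecker symbol $(\frac{-4d}{\cdot})$.

\begin{definition}
An integer $n$ is \emph{typical} if it is squarefree and
$\omega_j(n)\ge U-U^{2/3}$ for all four $j$. An integer
$d\in[(\log N)^{1/2},\log N]$ is \emph{$L_0$-admissible} if it is either a
prime congruent to $1$ modulo $4$ or twice an odd prime, and
\begin{equation}\label{eq:admissible}
 L(1,\chi_d)\le L_0,\qquad
 \Bigl|\sum_{p\in\cP_j}\frac{\chi_d(p)}p\Bigr|\le1\quad\text{for all four }j.
\end{equation}
\end{definition}

For such $d$, the field $\Q(\sqrt{-d})$ has ring of integers $\Z[\sqrt{-d}]$,
units $\pm1$, and class number $h=\frac2\pi\sqrt d\,L(1,\chi_d)$. No prime in
any $\cP_j$ ramifies. Let $\T:=\mathbb R/\pi\Z$, and let $\|\theta\|$ be the
distance from $\theta$ to $0$ in $\T$. With $\mathcal I$ the group of fractional
ideals, define
\[
 G:=(\mathcal I\times\T)\big/\{((z),-\arg z):z\in\Q(\sqrt{-d})^\times\}.
\]
This compact abelian group contains $\T$, and $G/\T$ is the class group. We
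write $G$ additively and give it Haar probability measure. If $[\fa]$ denotes
the image of $(\fa,0)$, then $[(z)]=\arg z$ and $[\bar\fa]=-[\fa]$.

A character $\xi$ of $G$ restricts to $\theta\mapsto e^{2ik\theta}$ on $\T$ for
some $k=k(\xi)\in\Z$, and each $k$ arises from $h$ characters. The functions
$\xi(\fa):=\xi([\fa])$ are Hecke characters. The real characters factor through
the class group. By genus theory there are exactly two of them, namely $1$ and
\begin{equation}\label{eq:genus}
 \fa\longmapsto(\Nm\fa,-d)_2,
\end{equation}
where $(\cdot,\cdot)_2$ is the $2$-adic Hilbert symbol. From now on all ideals
are nonzero and integral. For a finite set $A$ of positive integers, put
\[
 F_A(\xi):=\sum_{\Nm\fa\in A}\xi(\fa).
\]

\begin{theorem}\label{thm:energy}
Let $\gamma:=10^{-15}$. Fix $L_0\ge1$, an integer $r\ge1$, and $u$ sufficiently
large in terms of $r$. Let $N$ be sufficiently large in terms of these
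parameters, let $d$ be $L_0$-admissible, and put
\[
 K:=\bigl\lfloor N/(\sqrt d\,P_1^{ur})\bigr\rfloor.
\]
Then every set $A\subset[1,N]$ of typical integers satisfies
\[
 \sum_{|k(\xi)|\le K,\ \xi^2\ne1}|F_A(\xi)|^2\ll(1-\gamma/2)^rN^2,
\]
where the implied constant depends only on $L_0$.
\end{theorem}

\begin{remark}[Comparison with results on narrow sectors]
The distribution in almost all narrow sectors has been studied for Gaussian
primes by Huang, Liu and Rudnick~\cite{HLR}, and for Gaussian almost-primes by
J\"arviniemi and Ter\"av\"ainen~\cite{JT}. Those results use the special form of
the coefficients. In Theorem~\ref{thm:energy} the set of norms is arbitrary.
\end{remark}

In this section, implied constants depend only on $L_0$ unless otherwise
indicated. The terms $o(1)$ may also depend on $r$ and $u$. We put
$\Xi:=\{\xi:|k(\xi)|\le2K\}$.

\subsection{Spacing and character sums}

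An ideal is \emph{primitive} if no rational integer greater than $1$ divides it.
Ideals of squarefree norm are primitive. For an integer $M\ge1$, let
\[
 \Phi_M(g):=\sum_\xi\bigl(1-|k(\xi)|/M\bigr)_+\,\xi(g).
\]
This function vanishes outside $\T$. On $\T$ it is $h$ times a Fej\'er kernel, so
\begin{equation}\label{eq:fejer}
 0\le\Phi_M(\theta)\ll hM(1+M\|\theta\|)^{-2}.
\end{equation}

\begin{lemma}\label{lem:spacing}
If $\Nm\fa=a$, $\Nm\fb=b$ and $[\fa]-[\fb]=\theta\in\T$, then there are
$x,y\in\Z$ with
\begin{equation}\label{eq:identity}
 ab-x^2=dy^2=ab\sin^2\theta.
\end{equation}
For $X\ge d$ there are $O(X)$ primitive ideals of norm at most $X$. Summing
over these ideals, we have
\begin{align}
 \sum_\fa\Phi_M(g+[\fa])&\ll\sqrt d\,K+X\qquad(g\in G,\ M\le4K),
 \label{eq:rowsum}\\
 \sum_{\xi\in\Xi}\Bigl|\sum_\fa\alpha_\fa\xi(\fa)\Bigr|^2
 &\ll(\sqrt d\,K+X)\sum_\fa|\alpha_\fa|^2\qquad(\alpha_\fa\in\mathbb C).
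 \label{eq:sieve}
\end{align}
\end{lemma}

\begin{proof}
The ideal $\fa\bar\fb$ has a generator $x+y\sqrt{-d}$ of norm $ab$ and argument
$\theta$. This gives \eqref{eq:identity}. If $y=0$, then $b\fa=x\fb$, which for
primitive ideals forces $\fa=\fb$. Hence the primitive ideals of norm at most
$X$ give $\sqrt d/X$-separated points in each of the $h\ll\sqrt d$ cosets of
$\T$. The count and \eqref{eq:rowsum} follow from this and \eqref{eq:fejer}.
Finally, the left side of \eqref{eq:sieve} is at most
$2\sum_{\fa,\fb}|\alpha_\fa\alpha_\fb|\Phi_{4K}([\fa]-[\fb])$, and
\eqref{eq:rowsum} applies.
\end{proof}

We next prove a standard type of bound for
$Z(X,\xi):=\sum_{\Nm\fa\le X}\xi(\fa)$, with the uniformity that we need. We use
van der Corput's derivative test \cite[Theorems 5.9, 5.11, 5.13]{Tit}: if
$j\ge2$, $J=2^{j-1}$, and a smooth real function $f$ satisfies
$\lambda\le|f^{(j)}|\le\Lambda\lambda$ on an interval $I$ of length at most $R$,
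where $R\ge1$, then
\begin{equation}\label{eq:vdc}
 \sum_{s\in I\cap\Z}e^{2\pi if(s)}\ll
 1+\Lambda^{2/J}R\lambda^{1/(2J-2)}+R^{1-2/J}\lambda^{-1/(2J-2)}.
\end{equation}

\begin{lemma}\label{lem:weyl}
For every $E\ge1$ there is $c=c(E)\in(0,1/5]$ such that
$Z(X,\xi)\ll_EX^{1-c}$ whenever $\xi\ne1$, $|k(\xi)|\le X^E$ and
$d\le(\log X)^E$.
\end{lemma}

\begin{proof}
By reduction theory, each ideal class contains an ideal
$\fc=n(\Z+\varrho\Z)$, where $n=\Nm\fc\le2\sqrt d$,
$\operatorname{Im}\varrho=\sqrt d/n$, $|\Re\varrho|\le1/2$ and $|\varrho|\ge1$.
With $k=k(\xi)$ and $R=(X/n)^{1/2}=X^{1/2+o(1)}$, the inverse class contributes
$\frac12\overline{\xi(\fc)}\,\Sigma$ to $Z(X,\xi)$, where
\[
 \Sigma:=\sum_{z\in\Z+\varrho\Z,\ 0<|z|\le R}e^{2ik\arg z}.
\]
There are $X^{o(1)}$ classes.

Suppose first that $|k|\le R^{1/2}$. The summand has gradient $O(|k|/|z|)$, so
comparison with an integral gives
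$\Sigma=\mathbf 1_{k=0}\,\pi X/\sqrt d+O(R^{3/2+o(1)})$. If $k=0$, then $\xi$ is
a nontrivial class group character, and the main terms cancel.

Suppose next that $|k|>R^{1/2}$. Choose $j$ with
$R^{-3/2}<|k|R^{-j}\le R^{-1/2}$; then $2\le j\ll_E1$. Let $\beta>0$ be small.
Discard the $O_E(R^{2-\beta})$ points with $|z|\le R^{1-\beta}$ or
$|\sin(j\arg z)|\le R^{-\beta}$. Write $z=s+t\varrho$ and fix one of the $O(R)$
values of $t$, necessarily nonzero. The remaining $s$ fill $O_E(1)$ intervals of
length at most $2R$. On these, $f(s):=(k/\pi)\arg z$ satisfies
\[
 |f^{(j)}(s)|=\frac{(j-1)!}{\pi}\,\frac{|k\sin(j\arg z)|}{|z|^j}.
\]
Apply \eqref{eq:vdc} with $\lambda\asymp_E|k|R^{-j-\beta}$ and
$\Lambda=R^{(j+1)\beta}$. The sum over $s$ is
\[
 \ll_ER^{O_E(\beta)}\bigl(R^{1-1/(4J-4)}+R^{1-2/J+3/(4J-4)}\bigr).
\]
Since $3/(4J-4)\le3/(2J)$, this saves a power of $R$ when $\beta$ is small.
\end{proof}

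Let $Z^*(X,\xi)=\sum_e\mu(e)Z(X/e^2,\xi)$ be the corresponding sum over
primitive ideals. Use Lemma~\ref{lem:weyl} with $E=4$ for $e\le X^{1/4}$, and the
trivial bound for larger $e$. With the absolute constant $\eta:=c(4)/10$, we get
\begin{equation}\label{eq:Zstar}
 Z^*(X,\xi)\ll XN^{-5\eta}\qquad(N^{1/2}\le X\le N,\ \xi\in\Xi\setminus\{1\}).
\end{equation}

Let $\fP_j$ be the set of prime ideals with norm in $\cP_j$. By
\eqref{eq:admissible},
\[
 U_j:=\sum_{\fp\in\fP_j}\frac1{\Nm\fp}=U+O(1).
\]
Choose $\fp\in\fP_j$ at random with probability $1/(U_j\Nm\fp)$, and let
$\sigma_j$ be the law of $2[\fp]$. This measure is symmetric. We measure the
oscillation of $\xi$ on $\fP_j$ by
\[
 \kappa_j(\xi):=1-\widehat\sigma_j(\xi)
 =1-\frac1{U_j}\sum_{\fp\in\fP_j}\frac{\Re\xi^2(\fp)}{\Nm\fp}\in[0,2].
\]

\begin{lemma}\label{lem:top}
If $|k(\xi)|\le K$ and $\xi^2\ne1$, then $\kappa_3(\xi)\ge1/2$.
\end{lemma}

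\begin{proof}
We use Landau's lemma \cite[\S3.9, Lemma $\beta$]{Tit}. It states that if $L$ is
holomorphic on $|s-s_0|\le\rho$, has no zeros in the right half of this disc,
and satisfies $|L(s)/L(s_0)|<e^M$ on the disc with $M>1$, then
$-\Re(L'/L)(s_0)\le C_0M/\rho$ for an absolute constant $C_0$.

Let $L(s)=\sum_\fa\xi^2(\fa)\Nm\fa^{-s}$, $y=P_3$ and $c=c(u^2)$.
Lemma~\ref{lem:weyl} applies to $\xi^2$ for all $X\ge y$. By partial summation,
$L$ is holomorphic for $\Re s>1-c$, and
\[
 L(s)\ll_uy^{c/2}(\log y)^2\qquad(\Re s\ge1-c/2,\ |s|\le3).
\]
For $1+1/\log N\le s_0\le2$, the Euler product gives
$|L(s_0)|\gg(\log N)^{-2}$. We may thus take $\rho=c/2$ and $M=c\log y$, and
obtain $-\Re(L'/L)(s_0)\le2C_0\log y$.

Integrate this from $1+1/(u\log y)$ to $1+1/\log y$. By Mertens' estimates,
\[
 \log|L(1+1/\log Y)|=\sum_{\Nm\fp\le Y}\frac{\Re\xi^2(\fp)}{\Nm\fp}+O(1).
\]
Hence $\sum_{\fp\in\fP_3}\Re\xi^2(\fp)/\Nm\fp$ is bounded above by an absolute
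constant. The lemma follows because $U_3$ is large.
\end{proof}

Select one prime ideal above each split prime. For $P=2^iP_j$ with $i\ge0$, the
selected ideals of $\fP_j$ with norm in $(P,2P]$ form a \emph{block of size $P$},
and their conjugates form another. Thus $\fP_j$ is the disjoint union of
$O(u\log P_j)$ blocks. A block of size $P$ has at most $P$ elements, and all
products of its elements are primitive. The next lemma is the analogue of
\cite[Lemma 8]{MR}.

\begin{lemma}\label{lem:large}
Let $\fB$ be a block of size $P$ in $\fP_2$ or $\fP_*$, and let
$|\alpha_\fp|\le1$. Then
$|\sum_{\fp\in\fB}\alpha_\fp\xi(\fp)|\ge P^{1-\eta}$ for at most
$N^{2\eta+o(1)}$ characters $\xi\in\Xi$.
\end{lemma}

\begin{proof}
Let $m=\lceil\log N/\log P\rceil$. The $m$th power of the sum is supported on
primitive ideals of norm at most $(2P)^m$. The squared moduli of its
coefficients sum to at most $m!P^m$. By \eqref{eq:sieve}, the number of
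characters in question is $\ll(2m)^mP^{2\eta m}$. Here $P^m=N^{1+o(1)}$, and
$(2m)^m=N^{o(1)}$ because $\log P\ge\cL^2$.
\end{proof}

\subsection{Two lemmas on non-oscillating characters}

Put $\cT:=\{\xi\in\Xi:\kappa_1(\xi)\le1/2\}$. For sums much shorter than $N$,
the large sieve \eqref{eq:sieve} is wasteful on $\cT$. The first lemma removes
most of the loss.

\begin{lemma}\label{lem:amp}
If $NP_*^{-3u}\le Y\le N$ and $|\alpha_\fa|\le1$, then
\[
 \sum_{\xi\in\cT}\Bigl|\sum_{\Nm\fa\le Y}\alpha_\fa\xi(\fa)\Bigr|^2
 \le P_*^{o(1)}Y^2.
\]
\end{lemma}

\begin{proof}
Let $m:=\lceil6u\log P_*/\log P_1\rceil=o(\cL^3)$. Multiply $2m$ independent
random elements of $\fP_1$, and divide out the rational factors to obtain a
primitive ideal $\fr$. Then $\widehat\sigma_1(\xi)^{2m}=\mathbb E\,\xi(\fr^2)$.
This is nonnegative for all $\xi$, and at least $4^{-m}$ on $\cT$. Hence the sum
in the lemma is at most $2\cdot4^m\,\mathbb E\,I(\fr)$, where
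\[
 I(\fr):=\sum_{\Nm\fa,\Nm\fb\le Y}\Phi_{4K}([\fa\bar\fb\fr^2]).
\]
Put $Q:=(\Nm\fr)^2\le P_*^{25u^2}$. We claim that
\begin{equation}\label{eq:coincidence}
 I(\fr)\ll\bigl(Y^2+NY/\Nm\fr\bigr)(\tau(Q)\log N)^{O(1)}.
\end{equation}

A pair contributes only if $\fa\bar\fb\fr^2=(s+t\sqrt{-d})$ with $s,t\in\Z$.
Then $n:=s^2+dt^2\le R^2$, where $R:=Y\sqrt Q$. By \eqref{eq:fejer}, the pair
has weight $\ll hK(1+K|t|/R)^{-2}$. Each $(s,t)$ arises from at most $\tau(n)^2$
pairs. Since $\Z[\sqrt{-d}]/\fr^2\cong\Z/Q\Z$, the value of $t$ determines $s$
modulo $Q$.

If $t=0$, then $Q\mid s$. These terms contribute
$\ll hK(R/Q)(\tau(Q)\log N)^{O(1)}$. This is acceptable, since $hK\ll N$ and
$R/Q=Y/\Nm\fr$.

For $t\ne0$ we use Landreau's inequality~\cite{Lan}: for $n\le N^3$,
\[
 \tau(n)^2\ll\sum_{e\mid n,\ e\le N^{1/2}}\tau(e)^{O(1)}.
\]
The congruence $s^2\equiv-dt^2\pmod e$ has $O(\tau(e)\gcd(e,t))$ solutions.
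Indeed, let $p^\nu\,\|\,e$ and $p^\beta\,\|\,t$. If $2\beta\ge\nu$, there are
$p^{\lfloor\nu/2\rfloor}$ solutions modulo $p^\nu$. Otherwise, as $d$ is
squarefree, there are at most $2p^\beta$, or $4p^\beta$ when $p=2$.

Since $eQ\le R$, each solution modulo $e$ accounts for $O(R\gcd(e,Q)/(eQ))$
values of $s$. Moreover,
\[
 \sum_{t\ne0}\frac{\gcd(e,t)}{(1+K|t|/R)^2}
 \le\sum_{f\mid e}\sum_{t'\ne0}\frac f{(1+Kf|t'|/R)^2}\le\frac{2\tau(e)R}K.
\]
The terms with $t\ne0$ therefore contribute
\[
 \ll\frac{hR^2}Q\sum_{e\le N^{1/2}}\frac{\tau(e)^{O(1)}\gcd(e,Q)}e
 \ll Y^2(\tau(Q)\log N)^{O(1)}.
\]
This proves \eqref{eq:coincidence}.

Now build $\fr$ one prime at a time. A step either multiplies the norm by a
prime exceeding $P_1$, or cancels one of at most $2m$ prime factors already
present. A factor of norm $p$ is cancelled with probability at most $1/p$.
Hence each step multiplies the expectation of $(\Nm\fr)^{-1/2}$ by at most
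$(2m+1)P_1^{-1/2}\le P_1^{-1/4}$. Consequently
\[
 \mathbb E(\Nm\fr)^{-1}\le\mathbb E(\Nm\fr)^{-1/2}\le P_1^{-m/2}
 \le P_*^{-3u}\le Y/N.
\]
Since $4^m$, $\tau(Q)$ and $\log N$ are all $P_*^{o(1)}$, the lemma follows.
\end{proof}

The second lemma will remove the remaining loss.

\begin{lemma}\label{lem:transfer}
Let $\sigma$ be a symmetric probability measure on a compact abelian group, and
put $\kappa:=1-\widehat\sigma$. Let $H\ge3$, and let $f,\nu$ be measurable
functions with $|f|\le\nu\le H$. If
\[
 \sum_{\xi\ne1,\ \kappa(\xi)\le1/2}|\widehat\nu(\xi)|^2\le H^{-30},
\]
then $\sum_{\kappa(\xi)\le\gamma}|\widehat f(\xi)|^2\ll1+(\int\nu)^2$, with an
absolute constant.
\end{lemma}

\begin{proof}
Let $n:=\lceil\log H\rceil$, so that $H\le3^n$ and $n\le2\log H$. The function
$y:=2^{-\kappa/\gamma}$ is the Fourier transform of the probability measure
$e^{-s}\sum_is^i\sigma^{*i}/i!$, where $s=(\log2)/\gamma$. Put
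\[
 \psi:=\sum_{i=n}^{2n}\binom{2n}iy^i(1-y)^{2n-i}.
\]
Then $0\le\psi\le\min\{1,4^ny^n\}$, and $\psi\ge1/2$ where $\kappa\le\gamma$.
Also, $\psi$ is the Fourier transform of a measure of total variation at most
$9^n$. Define $\varphi$ by $\widehat\varphi=\psi\widehat f$. Then
$\|\varphi\|_\infty\le27^n$.

We first show that $|\varphi|^2$ has almost no spectrum in $\{\kappa>1/2\}$.
Write $\partial_t\varphi(g):=\varphi(g+t)-\varphi(g)$, and let $t_1,\dots,t_n$ be
independent with law $\sigma$. By Parseval's identity,
\begin{equation}\label{eq:differences}
 \mathbb E\|\partial_{t_1}\cdots\partial_{t_i}\varphi\|_2^2
 =\sum_\xi(2\kappa)^i|\widehat\varphi|^2.
\end{equation}
For $n/2\le i\le n$, the inequality $\kappa/\gamma\le2^{\kappa/\gamma}$ gives
$(2\kappa)^{i/2}\psi\le4^n(2\gamma)^{n/4}$. As $\|f\|_2\le3^n$, the square root
of \eqref{eq:differences} is then at most $12^n(2\gamma)^{n/4}$.

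By the Leibniz rule, $\partial_{t_1}\cdots\partial_{t_n}|\varphi|^2$ is a sum of
$2^n$ products. In each product, the $n$ differences are divided between a
translate of $\varphi$ and a translate of $\bar\varphi$. Bound the factor with
fewer differences by $54^n$ in $L^\infty$, and the other in $L^2$ as above. The
identity \eqref{eq:differences} for $|\varphi|^2$ now yields
\[
 \Bigl(\sum_{\kappa>1/2}\bigl|\widehat{|\varphi|^2}\bigr|^2\Bigr)^{1/2}
 \le\bigl(1296(2\gamma)^{1/4}\bigr)^n\le3^{-n}\le H^{-1}.
\]

Put $E:=\sum\psi|\widehat f|^2$ and $\mu:=\int\nu$. We have
$\|\varphi\|_2^2\le E$ and $\||\varphi|^2\|_2\le729^n\le H^{14}$. Apply
Parseval's identity, separating the trivial character, the other characters with
$\kappa\le1/2$, and the rest:
\[
 \int\nu|\varphi|^2\le\mu E+H^{-15}H^{14}+H\cdot H^{-1}\le\mu E+2.
\]
Finally, $E=\int f\bar\varphi\le\int\nu|\varphi|$. The Cauchy--Schwarz
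inequality gives $E^2\le\mu(\mu E+2)$, so $E\ll1+\mu^2$. The sum in the lemma is
at most $2E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
The characters with $|k(\xi)|\le K$ and $\xi^2\ne1$ are covered by the three
subsets
\[
 \Xi_1:=\{\kappa_1>\gamma\},\qquad \Xi_2:=\{\kappa_1\le\gamma<\kappa_2\},\qquad
 \Xi_3:=\{\kappa_2\le\gamma\}.
\]
We have $\kappa_j>\gamma$ on $\Xi_j$; for $j=3$ this follows from
Lemma~\ref{lem:top}.

\medskip\noindent
\textbf{Claim.} Let $j\in\{1,2,3\}$ and $NP_j^{-ur}\le X\le N$. Let
$S(\xi)=\sum_\fa\alpha_\fa\xi(\fa)$, where $|\alpha_\fa|\le1$ and $\fa$ runs over
ideals of squarefree norm at most $X$ with $\omega_*(\Nm\fa)\ge U/2$. Then
\begin{equation}\label{eq:lossless}
 \sum_{\xi\in\Xi_j}|S(\xi)|^2\ll X^2.
\end{equation}
It is essential that the constant does not depend on $r$ or $u$.

\medskip\noindent
\emph{Case $j=1$.} Here $X\ge\sqrt d\,K$, so \eqref{eq:sieve} suffices.

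\medskip\noindent
\emph{Case $j=2$.} For $\fp\in\fP_*$, let $P(\fp)$ be the size of its block.
Define a weight on primitive ideals by
\[
 v(\fa):=\frac2U\,\#\{\fp\in\fP_*:\fp\mid\fa,\ \Nm(\fa\fp^{-1})\le X/P(\fp)\}.
\]
It is supported on norms at most $2X$, and $|\alpha_\fa|\le v(\fa)\ll\log N$. By
Lemma~\ref{lem:spacing}, $\sum v(\fa)\ll XU_*/U\ll X$.

A product $\fp\fb$ is primitive exactly when $\fb$ is primitive and
$\bar\fp\nmid\fb$. Since $\xi(\fp\bar\fp)=1$, we obtain
\[
 V(\xi):=\sum_\fa v(\fa)\xi(\fa)
 =\frac2U\sum_{\fB}\Bigl(Z^*(X/P,\xi)\sum_{\fp\in\fB}\xi(\fp)
 -\sum_{\fp\in\fB}Z_\fp(\xi)\Bigr).
\]
Here $\fB$ runs over the blocks of $\fP_*$, $P$ is the size of $\fB$, and
$Z_\fp(\xi)$ is the sum of $\xi(\fc)$ over those $\fc$ for which $\bar\fp\fc$ is
primitive of norm at most $X/P$. We estimate the contribution of one block in
$\ell^2(\cT\setminus\{1\})$.
\begin{itemize}
\item By Lemma~\ref{lem:amp} with $Y=X/P^2$, the terms $Z_\fp$ contribute at
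most $P_*^{o(1)}X/P$ in total.
\item On the characters with $|\sum_{\fp\in\fB}\xi(\fp)|<P^{1-\eta}$,
Lemma~\ref{lem:amp} with $Y=X/P$ bounds the first term by
$P_*^{o(1)}XP^{-\eta}$.
\item On the remaining characters, Lemma~\ref{lem:large} and \eqref{eq:Zstar}
bound it by $XN^{-4\eta+o(1)}$.
\end{itemize}
There are $P_*^{o(1)}$ blocks, each with $P\ge P_*$. Hence, for large $N$,
\begin{equation}\label{eq:pseudo}
 \sum_{\xi\in\cT\setminus\{1\}}|V(\xi)|^2\le X^2P_*^{-\eta}.
\end{equation}

Now define functions on $G$ by
\[
 f(g):=\frac1X\sum_\fa\alpha_\fa\Phi_{2K}(g+[\fa]),\qquad
 \nu(g):=\frac1X\sum_\fa v(\fa)\Phi_{2K}(g+[\fa]).
\]
Their Fourier coefficients are $S(\xi)/X$ and $V(\xi)/X$, multiplied by
$(1-|k(\xi)|/(2K))_+$. We have $|f|\le\nu$ and $\int\nu\ll1$. By
\eqref{eq:rowsum}, $\nu\ll P_2^{ur}\log N$, so $\nu\le H:=P_2^{ur+1}$. Since
$P_*^{-\eta}\le H^{-30}$ for large $N$, \eqref{eq:pseudo} allows us to apply
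Lemma~\ref{lem:transfer} with $\sigma=\sigma_1$. As $\kappa_1\le\gamma$ and
$|\widehat f|\ge|S|/(2X)$ on $\Xi_2$, this proves \eqref{eq:lossless}.

\medskip\noindent
\emph{Case $j=3$.} If $\xi\in\Xi_3$, then
$\sum_{\fp\in\fP_2}\Re\xi^2(\fp)/\Nm\fp\ge1$. Hence one of the $O(u\cL^2)$
blocks of $\fP_2$ satisfies
$|\sum_{\fp\in\fB}(P/\Nm\fp)\xi^2(\fp)|\ge P^{1-\eta}$. The map
$\xi\mapsto\xi^2$ is two-to-one, so Lemma~\ref{lem:large} gives
$|\Xi_3|\le N^{3\eta}$. The Hal\'asz--Montgomery inequality and
\eqref{eq:Zstar} give
\[
 \sum_{\xi\in\Xi_3}|S(\xi)|^2
 \le\sum_\fa|\alpha_\fa|^2\cdot\max_{\xi\in\Xi_3}\sum_{\xi'\in\Xi_3}
 |Z^*(X,\xi\bar\xi')|\ll X(X+XN^{-2\eta}).
\]
The claim is proved.

\medskip
We now extract the saving on each $\Xi_j$. The function
$\lambda_\xi(n):=\sum_{\Nm\fa=n}\xi(\fa)$ is multiplicative. It vanishes at
inert primes, and $\lambda_\xi(p)=2\Re\xi(\fp)$ if $p=\fp\bar\fp$ splits. Let
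$q$ run over products of $r$ distinct split primes of $\cP_j$, and put
$\Theta:=U_j^r/r!$. Then
\[
 F_A(\xi)=\frac2\Theta\sum_q\lambda_\xi(q)S_q(\xi),\qquad
 S_q(\xi):=\sum_{q\Nm\fa\in A}\frac\Theta2
 \binom{\omega_j(q\Nm\fa)}r^{-1}\xi(\fa).
\]
Because $A$ consists of typical integers and $u$ is large in terms of $r$, the
binomial coefficients are at least $\Theta/2$. Thus $S_q$ satisfies the
hypotheses of the claim with $X=N/q$.

Summing over the split primes of $\cP_j$, we have $\sum2/p=U_j$ and
$\sum\lambda_\xi(p)^2/(2p)=U_j(1-\kappa_j(\xi)/2)$. Therefore
\[
 \sum_q\frac{2^r}q\le\Theta,\qquad
 \sum_q\frac{\lambda_\xi(q)^2}{2^rq}\le\Theta(1-\gamma/2)^r
 \quad(\xi\in\Xi_j).
\]
By the Cauchy--Schwarz inequality and \eqref{eq:lossless},
\[
 \sum_{\xi\in\Xi_j}|F_A(\xi)|^2
 \le\frac{4(1-\gamma/2)^r}\Theta\sum_q2^rq\sum_{\xi\in\Xi_j}|S_q(\xi)|^2
 \ll(1-\gamma/2)^rN^2.
\]
Summing over $j=1,2,3$ proves the theorem.
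\end{proof}

\section{Proof of the main result (Theorem~\ref{thm:main})}

\subsection{Choice of the field}

\begin{proposition}\label{prop:field}
For every $\delta_1>0$ there are $L_0$ and $C_1$, depending only on $\delta_1$,
such that the following holds for each fixed $u$ and all large $N$. Let
$\vartheta\in\Q_2^\times$, and let $A,B\subset[1,N]$ be sets of at least
$\delta_1N$ squarefree integers. Then there is an $L_0$-admissible $d$ with
\[
 d\le(\log N)^{\log2}e^{C_1\sqrt\cL},\qquad(\vartheta,-d)_2=1,\qquad
 F_A(1),F_B(1)\ge\delta_1N/4.
\]
\end{proposition}

We first define the family from which $d$ will be chosen. The group
$\Q_2^\times/\Q_2^{\times2}$ has eight elements, and at least four of them lie in
the kernel of $(\vartheta,\cdot)_2$. Six of them have the form $-\epsilon\ell_0$,
where either $\epsilon=1$ and $\ell_0\in\{1,5\}$, or $\epsilon=2$ and
$\ell_0\in\{1,3,5,7\}$. We may therefore fix such a pair with
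$(\vartheta,-\epsilon\ell_0)_2=1$.

Let $W$ and $C_1$ be large constants, and put
\[
 w:=\cL+C_1\sqrt\cL,\qquad D:=2^w\cL^2.
\]
Let $\cD$ be the set of $d=\epsilon\ell\in(D,2D]$ such that $\ell$ is prime,
$\ell\equiv\ell_0\pmod8$, and $-d\equiv1\pmod p$ for all odd primes $p\le W$.
Then $|\cD|\asymp_WD/\cL$. Every $d\in\cD$ has the first two properties in the
proposition, and lies in $[(\log N)^{1/2},\log N]$.

In this subsection, unmarked implied constants are absolute, and $N$ is large in
terms of all parameters. An integer is \emph{rough} if all its prime factors
exceed $W$.

\begin{lemma}\label{lem:family}
If $|\alpha_e|\le1$ and $\alpha_e$ is supported on rough integers
$1<e\le\exp(\cL^4)$, then
\[
 \frac1{|\cD|}\sum_{d\in\cD}\Bigl|\sum_e\frac{\alpha_e\chi_d(e)}e\Bigr|^2
 \ll W^{-1/2}.
\]
\end{lemma}

\begin{proof}
The sum of $1/(ee')$ over $e,e'>y$ with $ee'$ a square is at most
$\sum_{n>y}\tau(n^2)/n^2\ll y^{-1/2}$. We treat three ranges separately.

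For $e\le\cL^{20}$, expand the square. The terms with $ee'$ a square contribute
$O(W^{-1/2})$. For the other terms, the mean of $\chi_d(ee')$ is $O_W(1/\cL)$ by
the Siegel--Walfisz theorem, since $\log D\asymp\cL$. They contribute $o(1)$.

For $\cL^{20}<e\le D^{1/4}$, extend the average to all integers $d\in(D,2D]$, at
the cost of a factor $O_W(\cL)$. If $ee'$ is not a square, then
$|\sum_d(\frac{-d}{ee'})|\le ee'$. The mean square is thus
$\ll_W\cL(\cL^{-10}+D^{-1/2})=o(1)$.

Split the remaining range into $O(\cL^4)$ intervals $(E,2E]$. The eighth power of
each piece has length $O(E^8)$, where $E^8\ge D^2$, and its $n$th coefficient is
at most $\tau(n)^7/E^8$. The $\chi_d$ are distinct primitive characters of
conductor at most $8D$. By the multiplicative large sieve, the sum over $d$ of
the sixteenth power of the modulus of the piece is at most $\cL^{O(1)}$. By
H\"older's inequality, its root mean square is at most
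$\cL^{O(1)}|\cD|^{-1/16}$. These bounds sum to $o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:field}]
For a nonprincipal Dirichlet character $\psi$, put
\[
 L_W(\psi):=\sum_{e\text{ rough}}\frac{\psi(e)}e
 =\prod_{p>W}\Bigl(1-\frac{\psi(p)}p\Bigr)^{-1}.
\]
For $\psi=\chi_d$, or $\psi=\chi_d\chi_{d'}$ with $d\ne d'$, truncating the series
at $D^3$ causes an error $O_W(1/D)$. Apply Lemma~\ref{lem:family} with
$\alpha_e=1$ and with $\alpha_e=\chi_{d'}(e)$. We obtain
\begin{equation}\label{eq:Lmean}
 \sum_{d\in\cD}|L_W(\chi_d)-1|\ll\frac{|\cD|}{W^{1/4}},\qquad
 \sum_{d\ne d'}|L_W(\chi_d\chi_{d'})-1|\ll\frac{|\cD|^2}{W^{1/4}}.
\end{equation}
The lemma also controls the prime sums in \eqref{eq:admissible} for $j=1,2,*$.
For $j=3$ they are $o(1)$ by the Siegel--Walfisz theorem. Put
$L_0:=2\prod_{p\le W}(1-1/p)^{-1}$. For large $W$, the set $\cD_0$ of
$L_0$-admissible $d\in\cD$ with $|L_W(\chi_d)-1|\le W^{-1/8}$ then has at least
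$3|\cD|/4$ elements.

For $d\in\cD_0$, define
\[
 \rho_d(n):=\prod_{p\mid n,\ p>W}(1+\chi_d(p)),\qquad
 0\le\rho_d(n)\le2^{\omega(n)}.
\]
No prime $p\le W$ is inert. Hence a squarefree $n$ is the norm of at least
$\rho_d(n)$ ideals.

The Dirichlet series of $\rho_d$ and of $\rho_d\rho_{d'}$ are
\[
 \zeta(s)\prod_{p>W}\Bigl(1+\frac{\chi_d(p)}{p^s}\Bigr),\qquad
 \zeta(s)\prod_{p>W}
 \Bigl(1+\frac{(\chi_d+\chi_{d'}+\chi_d\chi_{d'})(p)}{p^s}\Bigr).
\]
For $d\ne d'$, each is the product of $\zeta(s)$, at most three nonprincipal
Dirichlet $L$-functions of modulus $O((\log N)^2)$, and an Euler product that is
$O_W(1)$ on $\Re s\ge3/4$. Perron's formula and the convexity bound therefore
give the mean values with a power-saving error. In particular,
\begin{equation}\label{eq:moments}
\begin{aligned}
 \sum_{n\le N}\rho_d(n)&=(1+O(W^{-1/8}))N,\\
 \sum_{n\le N}\rho_d(n)\rho_{d'}(n)
 &=(1+O(W^{-1/8}))L_W(\chi_d\chi_{d'})N+o(N).
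\end{aligned}
\end{equation}

We also need a tail bound. Every multiplicative $g$ with $0\le g(p^\nu)\le4$
satisfies \cite[\S III.3]{Ten}
\[
 \sum_{n\le N}g(n)\ll\frac N{\log N}\exp\Bigl(\sum_{p\le N}\frac{g(p)}p\Bigr).
\]
By the Siegel--Walfisz theorem,
$\sum_{W<p\le N}\chi_d(p)/p=\log L_W(\chi_d)+O(1)=O(1)$. Taking
$g=\rho_d\,t^\omega$ with $t=1+\cL^{-1/2}$, we obtain
\begin{equation}\label{eq:tail}
 \sum_{n\le N,\ \omega(n)>w}\rho_d(n)\ll t^{-w}e^{\sqrt\cL}N\ll e^{-C_1}N.
\end{equation}
The same bound holds with $1$ in place of $\rho_d$. Let
$\mathcal N:=\{n\le N:\omega(n)\le w\}$ and $A':=A\cap\mathcal N$. For large
$C_1$ we have $|A'|\ge\delta_1N/2$.

Let $\cD'$ be the set of $d\in\cD_0$ with $\sum_{a\in A'}\rho_d(a)<|A'|/2$, and
suppose that $|\cD'|\ge|\cD|/4$. Let $Y(n)$ be the average of $\rho_d(n)$ over
$\cD'$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:variance-lower}
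 \sum_{n\in\mathcal N}(Y(n)-1)^2\ge|A'|/4\ge\delta_1N/8.
\end{equation}
On the other hand, the diagonal terms of $\sum_{\mathcal N}Y^2$ contribute
$O(2^wN/|\cD|)=o(N)$. In the other terms, extend the sum to all $n\le N$ and use
\eqref{eq:Lmean} and \eqref{eq:moments}. This gives
$\sum_{\mathcal N}Y^2\le(1+O(W^{-1/8}))N$. By \eqref{eq:moments} and
\eqref{eq:tail}, we also have
$\sum_{\mathcal N}Y\ge(1-O(W^{-1/8}+e^{-C_1}))N$. Hence
\[
 \sum_{n\in\mathcal N}(Y(n)-1)^2\ll(W^{-1/8}+e^{-C_1})N.
\]
This contradicts \eqref{eq:variance-lower} if $W$ and $C_1$ are large in terms of
$\delta_1$.

Thus $F_A(1)\ge\delta_1N/4$ for all but at most $|\cD|/4$ elements of $\cD_0$.
The same holds for $B$, so some $d\in\cD_0$ works for both sets.
\end{proof}

\subsection{Counting coincidences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first reduce to squarefree integers. Write each $a\in A$ as $f^2a'$ with $a'$
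squarefree, and let $f_0:=\lceil2/\delta\rceil$. At most $\delta N/2$ integers
$a\le N$ have $f>f_0$. Hence at least $\delta N/(16f_0)$ elements of $A$ share the
same $f\le f_0$ and the same class of $a'$ in $\Q_2^\times/\Q_2^{\times2}$. Replace
$A$ by the set of their squarefree parts, and do the same for $B$. Restoring the
square factors multiplies $ab-x^2$ by a square of size at most $f_0^4$, so it
suffices to treat the new sets. By keeping $\lfloor\delta N/(32f_0)\rfloor$
elements of each, we may make them disjoint. All products $ab$ now lie in a single
class $\vartheta\Q_2^{\times2}$, and none of them is a perfect square.

Put $\delta_1:=\delta/(100f_0)$, and take $L_0$ and $C_1$ from
Proposition~\ref{prop:field}. Next choose $r$ so large that the bound in
Theorem~\ref{thm:energy} is at most $\delta_1^2N^2/30$. By the Tur\'an--Kubilius
inequality, only $O(NU^{-1/3})$ squarefree integers up to $N$ fail to be typical.
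Choose $u$ so large that Theorem~\ref{thm:energy} applies, and that discarding
these integers leaves $|A|,|B|\ge\delta_1N$. All these constants depend only on
$\delta$. Let $d$ be given by Proposition~\ref{prop:field}.

Selberg's minorant \cite[Chapter 1]{Mon} is a real trigonometric polynomial
$\Psi(\theta)=\sum_{|k|\le K}b_ke^{2ik\theta}$ on $\T$ satisfying
\[
 \Psi\le\mathbf 1_{\{\|\theta\|\le\pi/(K+1)\}},\qquad
 b_0=\frac1{K+1},\qquad|b_k|\le\frac3{K+1}.
\]
Its extension by zero to $G$ is $h^{-1}\sum_\xi b_{k(\xi)}\xi$. Therefore
\[
 h(K+1)\sum_{\Nm\fa\in A,\ \Nm\fb\in B}\Psi([\fa]-[\fb])
 =(K+1)\sum_{|k(\xi)|\le K}b_{k(\xi)}F_A(\xi)\overline{F_B(\xi)}.
\]
By \eqref{eq:genus} and the condition $(\vartheta,-d)_2=1$, each of the two real
characters contributes $F_A(1)F_B(1)\ge\delta_1^2N^2/16$ to the right side. By
Theorem~\ref{thm:energy} and the Cauchy--Schwarz inequality, the other characters
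contribute at most $\delta_1^2N^2/10$ in absolute value. The total is positive.

Hence there are ideals $\fa,\fb$ with norms $a\in A$ and $b\in B$ such that
$[\fa]-[\fb]=\theta\in\T$ and $\|\theta\|\le\pi/(K+1)$. Since $ab$ is not a
square, \eqref{eq:identity} gives an integer $x$ with
\[
 0<ab-x^2\le\frac{\pi^2N^2}{(K+1)^2}\le\pi^2d\,\cL^{40ur}
 \le(\log N)^{\log2}e^{(C_1+1)\sqrt\cL}.
\]
This proves the theorem with $C=C_1+2$.
\end{proof}

\section{An application to fractional parts of square roots}

For a set $B\subset\{1,\dots,N\}$ with $|B|>\sqrt N$ and a positive integer $a$,
let $m_B(a)$ be the least nonzero fractional part of $\sqrt{ab}$ with $b\in B$.
For most $a$, its size hardly depends on the dense set $B$.

\begin{theorem}\label{thm:application}
Fix $\delta,\varepsilon>0$, and let $B\subset\{1,\dots,N\}$ satisfy
$|B|\ge\delta N$. Then
\[
 (\log N)^{\log2-\varepsilon}\le N\,m_B(a)\le(\log N)^{\log2+\varepsilon}
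\]
for all but $o(N)$ integers $a\le N$, uniformly in $B$.
\end{theorem}

We need a variant of \cite[Proposition 4.1]{GS} that allows both signs.

\begin{lemma}\label{lem:residues}
Let $\cL/2\le w\le2\cL$ and $T:=2^w\cL^{-3}$. Only $O(N/\cL)$ integers $n\le N$
with $\omega(n)\ge w$ divide a number of the form $x^2-t$, where $|t|\le T$ and
$t$ is not a perfect square.
\end{lemma}

\begin{proof}
Fix $t$, and let $\psi=(\frac{4t}\cdot)$. This is a nonprincipal real character
modulo $4|t|$. The convolution $1*\psi$ is nonnegative, and the hyperbola method
gives
\[
 \sum_{n\le N}(1*\psi)(n)=NL(1,\psi)+O(|t|\sqrt N)\ll N\cL.
\]
If $n\mid x^2-t$, then $\psi(p)=1$ for every $p\mid n$ with $p\nmid2t$, while
$\psi(p)=0$ for $p\mid2t$. So if $\omega(n)\ge w$, then
$(1*\psi)(n)\ge2^{w-1}/\tau(|t|)$. The number of integers in question is therefore
\[
 \ll2^{-w}N\cL\sum_{1\le t\le T}\tau(t)\ll N/\cL.\qedhere
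\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:application}]
Let $b$ attain the minimum, and put $x=\lfloor\sqrt{ab}\rfloor$ and $t=x^2-ab$.
Then $t<0$, $a\mid x^2-t$, and $|t|\le2Nm_B(a)$. Almost all $a\le N$ have
$\omega(a)\ge\cL-\cL^{2/3}$, so the lower bound follows from
Lemma~\ref{lem:residues}.

Fix $0<\delta'\le\delta$, and suppose that the upper bound fails on a set $A$ of at
least $\delta'N$ integers. Remove from $A$ and $B$ all elements up to $\delta'N/2$.
Theorem~\ref{thm:main} gives $a\in A$, $b\in B$ and $x\ge0$ with
\[
 0<\sqrt{ab}-x\le\frac{ab-x^2}{\sqrt{ab}}\le\frac{(\log N)^{\log2+o(1)}}N.
\]
For large $N$, this contradicts the definition of $A$.
\end{proof}

\section{A concluding remark}

We finish by showing that Theorem~\ref{thm:main} is sharp even when $ab-x^2$ may
have either sign. Lemma~\ref{lem:residues} leaves open only the possibility that
$x^2-ab$ is a perfect square, and a congruence condition excludes this.

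\begin{proposition}\label{prop:sharp}
For every $0<\delta<1/4$ there is $c>0$ such that, for all large $N$,
\[
 \Delta(N,\delta)\ge(\log N)^{\log2}\exp\bigl(c\sqrt{\log\log N}\bigr).
\]
\end{proposition}

\begin{proof}
Since $\omega(2n)=\omega(n)+O(1)$, the Erd\H os--Kac theorem holds among the even
integers, and hence among the odd integers. So for a sufficiently small $c>0$ and
$w:=\cL+2c\sqrt\cL$, the number of odd $a\le N$ with $\omega(a)\ge w$ is
$(\delta'+o(1))N$ for some $\delta'>\delta$. Let $A$ consist of these integers,
with the exceptions in Lemma~\ref{lem:residues} removed, and let
\[
 B:=\{b\le N:b\equiv2\pmod4\}.
\]
For large $N$, both sets have at least $\delta N$ elements.

If $a\in A$, $b\in B$ and $x\in\Z$, then $t:=x^2-ab$ is congruent to $2$ or $3$
modulo $4$, so it is not a perfect square. Since $a\mid x^2-t$, the definition of
$A$ gives
\[
 |ab-x^2|>2^w\cL^{-3}\ge(\log N)^{\log2}e^{c\sqrt\cL}.\qedhere
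\]
\end{proof}

\end{document}
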